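# The real integral Hodge conjecture for Calabi–Yau and abelian threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the real integral Hodge conjecture for every smooth projective real threefold with trivial canonical bundle. This answers the Calabi–Yau case of a question of Benoist and Wittenberg, and a question of de Gaay Fortman on abelian threefolds. We also determine exactly in which components of the space of smooth real surfaces in $\mathbb P^3$ the real Noether–Lefschetz locus is dense.

## 1. Introduction

Let $G=\mathrm{Gal}(\mathbb C/\mathbb R)=\{1,\sigma\}$, and let $\mathbb Z(j)$ be $\mathbb Z$ with $\sigma$ acting by $(-1)^j$. For a real variety $Y$, we write $H^k(Y,\mathbb Z(j))$ and $H^k_G(Y,\mathbb Z(j))$ for the singular and Borel equivariant cohomology of $Y(\mathbb C)$.

Throughout, $X$ is a smooth projective geometrically connected threefold over $\mathbb R$. Following Benoist and Wittenberg [BW1], let
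$$\mathrm{Hdg}^4_G(X,\mathbb Z(2))_0\subset H^4_G(X,\mathbb Z(2))$$
be the group of classes whose image in $H^4(X,\mathbb C)$ has type $(2,2)$ and whose restriction to every real point is zero. It contains the classes of real algebraic curves. The *real integral Hodge conjecture* for $X$ asserts that these classes generate it. The corresponding statements in the other degrees always hold for threefolds.

### Previous results

Over $\mathbb C$, Voisin [V1] proved the integral Hodge conjecture for uniruled and Calabi–Yau threefolds, and Grabowski [Gra] proved it for abelian threefolds. Totaro [To] treated all threefolds of Kodaira dimension zero with $h^0(K)>0$.

Benoist and Wittenberg asked whether the real conjecture holds for one-cycles on uniruled threefolds, Calabi–Yau threefolds and rationally connected varieties [BW1, Question 2.16]. The following was known.

* They proved it for conic bundle threefolds, Fano threefolds without real points, and many del Pezzo fibrations [BW2].
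* A recent preprint of Wu [Wu] obtains the uniruled and rationally connected cases. Its method rests on very free rational curves, so it does not apply when the canonical bundle is trivial.
* De Gaay Fortman asked the same question for abelian threefolds $A$ [dGF, Question 1.1]. He proved the conjecture modulo torsion. He proved it in full when $A(\mathbb R)$ is connected, and when $A$ is the product of a surface and an elliptic curve with connected real locus.

To our knowledge, the Calabi–Yau case was open even for quintic threefolds.

### New results

**Theorem A.** *If the canonical bundle of $X_{\mathbb C}$ is trivial, then the cycle class map*
$$\mathrm{CH}_1(X)\longrightarrow \mathrm{Hdg}^4_G(X,\mathbb Z(2))_0$$
*is surjective. In particular, the real integral Hodge conjecture holds for all projective Calabi–Yau threefolds and all abelian threefolds over $\mathbb R$.*

Torsion classes are included, and there is no hypothesis on $X(\mathbb R)$.

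**Corollary B.** *Suppose moreover that $X(\mathbb C)$ is simply connected. Then every class in $H_1(X(\mathbb R),\mathbb Z/2)$ is the class of a real algebraic one-cycle. Furthermore, $X$ contains a geometrically irreducible curve of even geometric genus, even if $X(\mathbb R)=\emptyset$.*

The main tool is a general existence theorem for real Noether–Lefschetz loci, Theorem 4.1. It also gives the following dichotomy.

**Theorem C.** *Let $d\ge4$, and let $\mathcal K$ be a connected component of the space of smooth surfaces $S\subset\mathbb P^3_{\mathbb R}$ of degree $d$. If*
$$\chi(S(\mathbb R))=\tfrac13(2d^3-6d^2+7d)$$
*on $\mathcal K$, then $\mathrm{Pic}(S)$ has rank one for every $S\in\mathcal K$. Otherwise, the surfaces with $\operatorname{rank}\mathrm{Pic}(S)\geq2$ are dense in $\mathcal K$.*

Benoist [Be] proved density for surfaces without real points, and observed that it fails for quartics whose real locus consists of ten spheres.

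### The method

Our argument has a parallel in the way Biswas, García-Prada and Hurtubise [BGH] study real Hitchin systems. Over a real point of the base, they replace the fibre by its Prym lattice $\Lambda$ with an involution. The fixed locus of the Prym torus then has a discrete part, the component group $(\tfrac12\Lambda_-)/\pi_-(\Lambda)$, and a connected part $V_+/\Lambda_+$.

A similar description holds for a linear system of surfaces $S\subset X$, with the kernel of the Gysin map as Prym lattice. A real Hodge class on $X$ gives a fixed point of the Prym torus, and the two steps of the proof can be phrased in these terms.

1. The point lies in the identity component when $S(\mathbb R)$ is a Heegaard surface of $X(\mathbb R)$ (§3).
2. The identity component is swept out by classes that have type $(1,1)$ on nearby real surfaces (§4).

Producing curves from Noether–Lefschetz loci is Voisin's strategy [V1]. Its real version [Be, BW2] requires Green's infinitesimal criterion to hold at a class in a prescribed eigenspace of complex conjugation, on a prescribed component of the real parameter space. This does not follow from the criterion for a general complex class. We overcome the difficulty with the Ax–Schanuel theorem of Bakker and Tsimerman [BT], which controls every nonzero real $(1,1)$-class in the vanishing cohomology of a very general surface. Over $\mathbb C$, the use of Ax–Schanuel to produce Hodge loci is due to [BKU, ES, KU]; see also [Ma].

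## 2. The Prym torus of a linear system

We use three standard facts from [BW1, §§1–2]. Here $i:S\hookrightarrow X$ is a smooth real surface.

* **(E1)** The group $H^k_G(Y,\mathbb Z(j))$ is finitely generated, and $H^k_G(Y,\mathbb Z(j))\otimes\mathbb Q=H^k(Y,\mathbb Q(j))^G$.
* **(E2)** There is an exact Gysin sequence, in which $i_*$ is compatible with push-forward of cycles:
$$H^2_G(S,\mathbb Z(1))\xrightarrow{i_*}H^4_G(X,\mathbb Z(2))\to H^4_G(X\setminus S,\mathbb Z(2)).$$
* **(E3)** (Krasnov.) A class in $H^2_G(S,\mathbb Z(1))$ whose image in $H^2(S,\mathbb C)$ has type $(1,1)$ is the class of a divisor defined over $\mathbb R$.

Let $L$ be a very ample line bundle on $X$. Let $B\subset|L|=\mathbb P^N_{\mathbb R}$ parametrize the smooth surfaces $S_b$. A *real ball* is an open ball $\Delta\subset B(\mathbb C)$, in an affine chart defined over $\mathbb R$, centred at a real point. Put $\Delta(\mathbb R)=\Delta\cap B(\mathbb R)$.

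Over a real ball we identify all the groups $H^2(S_b,\mathbb Z(1))$ by parallel transport. The group $G$ acts on this common group through $\tau=-\sigma^*$. Define the *Prym lattice*
$$\Lambda=\ker\big(i_*:H^2(S_b,\mathbb Z(1))\to H^4(X,\mathbb Z(2))\big)/\text{torsion},\qquad V=\Lambda\otimes\mathbb R .$$
Thus $V$ is the vanishing cohomology. By the hard Lefschetz theorem,
$$H^2(S_b,\mathbb Q(1))=i^*H^2(X,\mathbb Q(1))\oplus\Lambda_{\mathbb Q}.\tag{1}$$
This is a flat, $\tau$-stable decomposition of Hodge structures, orthogonal for the intersection form $Q$.

We ignore Tate twists when numbering Hodge types. The Hodge filtration on $V_{\mathbb C}$ is $F^2_b\subset F^1_b=(F_b^2)^\perp$. Put $p=\dim F^2_b$. Extend $\tau$ complex linearly. Since $\sigma:S_{\bar b}\to S_b$ is antiholomorphic,
$$\tau\big(\overline{F^k_b}\big)=F^k_{\bar b}.\tag{2}$$
Let $V_\pm$ be the eigenspaces of $\tau$ on $V$. Put $\Lambda_\pm=\Lambda\cap V_\pm$ and $\pi_\pm=(1\pm\tau)/2$.

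**Lemma 2.1.** *Let $b\in\Delta(\mathbb R)$. The map $V_+\otimes\mathbb C\to V_{\mathbb C}/F^1_b$ is surjective. The number $h_+=\dim_{\mathbb R}(V_+\cap F_b^1)$ is independent of $b$, and*
$$2h_+=\dim V^{1,1}+\operatorname{tr}(\tau|V).\tag{3}$$

*Proof.* By (2), $\tau$ exchanges $V^{2,0}_b$ and $V_b^{0,2}$ and preserves $V^{1,1}_b$. If $\eta\in V^{0,2}_b$, then $\eta+\tau\eta$ lies in $V_+\otimes\mathbb C$ and is congruent to $\eta$ modulo $F^1_b$. This proves surjectivity.

The trace of $\tau$ on $V_b^{2,0}\oplus V_b^{0,2}$ is zero, and $V_b^{1,1}$ is the complexification of $V\cap F^1_b$. This gives (3). ∎

The *Prym torus* is $T=V/\Lambda$. The lattice computation of [BGH, Proposition 3.2], which does not use a complex structure, gives
$$0\to V_+/\Lambda_+\to T^\tau\xrightarrow{\ \pi_-\ }(\tfrac12\Lambda_-)/\pi_-(\Lambda)\to0.\tag{4}$$

Let $\alpha\in\mathrm{Hdg}^4_G(X,\mathbb Z(2))_0$. By the Lefschetz hyperplane theorem, its image in $H^4(X,\mathbb Z(2))$ lifts to $H^2(S_b,\mathbb Z(1))$. The $V$-component of a lift gives a well-defined point $t(\alpha)\in T^\tau$.

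If $\alpha$ is the class of a real divisor on a real surface $S_b$, then $t(\alpha)$ has trivial image in the component group of (4), and it is represented by a vector of $V_+\cap F^1_b$. The next two sections arrange these two conditions, in a form that also keeps track of equivariant torsion.

## 3. Reaching the identity component

Fix a very ample line bundle $H$ on $X$. Fix a self-indexing Morse function $g$ on the closed $3$-manifold $X(\mathbb R)$, which may be empty, disconnected or non-orientable. Put $\Sigma=g^{-1}(3/2)$.

Morse theory, applied to $g$ and to $3-g$, shows that $X(\mathbb R)\setminus\Sigma$ has the homotopy type of a finite graph.

**Lemma 3.1.** *For every sufficiently large $m$, there is a smooth real surface $S\in|2mH|$ such that $S(\mathbb R)$ is ambient isotopic to $\Sigma$ in $X(\mathbb R)$.*

*Proof.* If $X(\mathbb R)=\emptyset$, take any smooth real member. Otherwise, let $x_0,\dots,x_k$ be a real basis of $H^0(X,H)$, and put $q=\sum x_j^2$. The functions $x_jx_l/q$ embed $X(\mathbb R)$ in a Euclidean space. By the Weierstrass theorem, $g-3/2$ is a $C^1$-limit of polynomials in these functions.

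Such a polynomial has the form $s/q^m$, with $s$ a real section of $2mH$. We can increase $m$ by multiplying $s$ by powers of $q$. By Bertini's theorem, an arbitrarily small real perturbation of $s$ has smooth zero scheme $S$. Since $3/2$ is a regular value of $g$, the zero set of a function sufficiently $C^1$-close to $g-3/2$ is ambient isotopic to $\Sigma$. ∎

The next statement is a form of the real weak Lefschetz theorem; compare [BW1, §1.5].

**Proposition 3.2.** *Let $S$ be as in Lemma 3.1. Every $\alpha\in H^4_G(X,\mathbb Z(2))$ that vanishes at all real points lies in $i_*H^2_G(S,\mathbb Z(1))$.*

*Proof.* Put $U=X\setminus S$. By (E2), it suffices to show that $\alpha|_U=0$.

The space $U(\mathbb R)$ has the homotopy type of a finite graph. Since $H^3(G,\mathbb Z)=0$ and $H^4(G,\mathbb Z)=\mathbb Z/2$, the Künneth formula gives
$$H^4_G(U(\mathbb R),\mathbb Z(2))=H^4(U(\mathbb R)\times BG,\mathbb Z)=H^0(U(\mathbb R),\mathbb Z/2).$$
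This identification is given by restriction to points. Hence $\alpha$ vanishes on $U(\mathbb R)$.

Now put $R^k(j)=H^k_G(U(\mathbb C),U(\mathbb R);\mathbb Z(j))$. It remains to show that $R^4(2)=0$.

As $U$ is a smooth affine threefold, $H^k(U(\mathbb C),\mathbb Z)=0$ for $k\ge4$. Also $H^k(U(\mathbb R),\mathbb Z)=0$ for $k\geq2$. Therefore
$$H^k(U(\mathbb C),U(\mathbb R);\mathbb Z)=0\qquad(k\ge4).$$
The sequence $0\to\mathbb Z(j+1)\to\mathbb Z[G]\to\mathbb Z(j)\to0$ gives exact sequences
$$H^k(U(\mathbb C),U(\mathbb R);\mathbb Z)\to R^k(j)\to R^{k+1}(j+1).$$
Thus $R^4(2)$ injects into $R^7(5)$.

The group $G$ acts freely outside $U(\mathbb R)$. So $R^7(5)$ is a seventh sheaf cohomology group of the six-dimensional space $U(\mathbb C)/G$, and it vanishes. ∎

In particular, for these surfaces every point $t(\alpha)$ lies in the identity component of $T^\tau$.

## 4. Sweeping out the identity component

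In this section $X$ and $L$ are arbitrary, as in §2. The *period map* on a real ball is $\varphi(b)=F^2_b$.

**Theorem 4.1.** *Let $\Delta$ be a real ball. Assume that*

1. *$\dim V\ge5$ and $p\ge1$;*
2. *the generic rank of $d\varphi$ is at least $p$;*
3. *$h_+>0$.*

*Then the set*
$$C_\Delta=\bigcup_{b\in\Delta(\mathbb R)}V_+\cap F^1_b$$
*contains a nonempty open cone of $V_+$. Consequently, it meets every translate of every full lattice in $V_+$.*

Hypothesis 3 is necessary, since otherwise $C_\Delta=\{0\}$.

### Results used in the proof

Consider a polarized integral variation of Hodge structure on a smooth irreducible quasi-projective complex variety. Its *algebraic monodromy group* $\mathbf H$ is the identity component of the Zariski closure of the monodromy group. For an irreducible subvariety $B'$ of the base, we define $\mathbf H_{B'}$ using the smooth locus of $B'$.

**(H1)** (Theorem of the fixed part [Sc].) If $\mathbf H$ is trivial, the period map is locally constant.

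**(H2)** ([CDK]; [An, Theorem 1].) Outside a countable union of proper closed algebraic subvarieties, the Mumford–Tate group equals the generic Mumford–Tate group $\mathbf M$. Such points are called *Hodge generic*. The group $\mathbf H$ is a normal subgroup of $\mathbf M^{\rm der}$.

**(H3)** (Deligne [De, §4.4].) For the vanishing cohomology $V$ of the smooth hyperplane sections of a smooth projective threefold, the monodromy group is either finite or Zariski dense in $O(V_{\mathbb C},Q)$.

**(H4)** (Ax–Schanuel [BT, Theorem 1.1].) Let $\varphi:\Delta\to\check D$ be the period map on a ball in the base $B$, where $\check D$ is the $\mathbf H(\mathbb C)$-orbit of the Hodge flag. Let $Y\subset\check D$ be a closed irreducible algebraic subvariety. Let $Z\subset\varphi^{-1}(Y)$ be an irreducible analytic subset with
$$\operatorname{codim}_\Delta Z<\operatorname{codim}_{\check D}Y.$$
Then $Z$ lies in a closed irreducible algebraic subvariety $B'\subset B$ with $\mathbf H_{B'}\subsetneq\mathbf H$.

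To obtain this formulation, apply the cited theorem to $B\times Y$. The graph of the period map has codimension $\dim\check D$ in $B\times\check D$. So a component of its intersection with $B\times Y$ that contains the graph of $\varphi|_Z$ has smaller codimension than expected. Hence $Z$ lies in a proper weakly special subvariety. Weakly special subvarieties are maximal among the irreducible subvarieties with their algebraic monodromy group (see [KU, §2.2]), so a proper one has smaller group than $B$. Passing to a finite étale cover of $B$ does not affect the statement.

### Proof of Theorem 4.1

*Step 1: the monodromy group.* The period map is nonconstant, so (H1) and (H3) give $\mathbf H=SO(V,Q)$. The group $\mathbf M$ consists of similitudes of $Q$. Hence (H2) gives $\mathbf M^{\rm der}=SO(V,Q)$. Since $\dim V\ge5$, this group has no nontrivial proper connected normal algebraic subgroup.

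As $h_+>0$, we have $\dim V>2p$. Thus $\check D$ is the variety of all isotropic $p$-planes in $V_{\mathbb C}$.

*Step 2: a Noether–Lefschetz locus of the expected dimension.* A proper closed analytic subset of $\Delta$ meets $\Delta(\mathbb R)$ in a set of measure zero. We can therefore choose a Hodge generic point $b_0\in\Delta(\mathbb R)$ at which $d\varphi$ has its maximal rank $r\ge p$.

Choose $0\ne\lambda_0\in V_+\cap F^1_{b_0}$; it need not be rational. It is a real primitive class of type $(1,1)$, so $Q(\lambda_0,\lambda_0)\ne0$ by the Hodge index theorem. Put
$$Y=\{P\in\check D: P\subset\lambda_0^\perp\},\qquad Z=\varphi^{-1}(Y)=\{b\in\Delta:\lambda_0\in F_b^1\}.$$
In a nondegenerate quadratic space of dimension $n\ge2p$, the isotropic $p$-planes form a variety of pure dimension $p(n-p)-p(p+1)/2$. Applying this to $V_{\mathbb C}$ and to $\lambda_0^\perp$ shows that $Y$ has pure codimension $p$ in $\check D$. We claim that
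$$\dim_{b_0}Z\le N-p.\tag{5}$$

Suppose instead that an irreducible component $Z'$ of $Z$ through $b_0$ has codimension less than $p$. Its image lies in an irreducible component of $Y$. By (H4), $Z'$ lies in an irreducible subvariety $B'$ with $\mathbf H_{B'}\subsetneq SO(V,Q)$.

Since $B'$ contains the Hodge generic point $b_0$, its generic Mumford–Tate group is $\mathbf M$. By (H2), $\mathbf H_{B'}$ is normal in $SO(V,Q)$, and so it is trivial. By (H1) and continuity, $\varphi$ is constant on each irreducible analytic component of $B'\cap\Delta$. In particular, it is constant on $Z'$.

But near $b_0$ the fibres of $\varphi$ have codimension $r\ge p$. This contradiction proves (5).

*Step 3: the complex incidence manifold.* Put $W=V_+\otimes\mathbb C$. By Lemma 2.1, we may shrink $\Delta$ to a real ball centred at $b_0$ on which $W\to V_{\mathbb C}/F^1_b$ is always surjective. Then
$$I=\{(b,\lambda)\in\Delta\times W:\lambda\in F^1_b\}$$
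is a holomorphic vector bundle over $\Delta$. It is a connected complex manifold of dimension $N+\dim W-p$.

Let $\psi:I\to W$ be the projection. Its fibre over $\lambda_0$ is $Z\cap\Delta$. By (5), this fibre has dimension at most $\dim I-\dim W$ at $(b_0,\lambda_0)$. By upper semicontinuity of fibre dimension, the same bound holds at all nearby points of $I$.

Some of these points lie in the dense open set where $d\psi$ has maximal rank. At such a point, the constant rank theorem shows that this rank is $\dim W$. Hence the set where $d\psi$ is not surjective is a proper closed analytic subset of $I$.

*Step 4: real points.* If $(b,\lambda)\in I$, then $\bar\lambda\in W$, and $\bar\lambda=\tau\bar\lambda\in F^1_{\bar b}$ by (2). So $(b,\lambda)\mapsto(\bar b,\bar\lambda)$ is an antiholomorphic involution of $I$. Its fixed locus is
$$I(\mathbb R)=\{(b,\lambda):b\in\Delta(\mathbb R),\ \lambda\in V_+\cap F^1_b\}.$$
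This set is nonempty, and in suitable local holomorphic coordinates it is $\mathbb R^{\dim I}\subset\mathbb C^{\dim I}$. It is therefore not contained in a proper closed analytic subset of $I$.

Choose a point of $I(\mathbb R)$ where $d\psi$ is surjective. There, $d\psi$ is the complexification of the differential of $I(\mathbb R)\to V_+$, so this real map is a submersion at that point. Its image $C_\Delta$ thus has nonempty interior.

The set $C_\Delta$ is stable under scaling, so it contains a nonempty open cone. Such a cone contains balls of arbitrarily large radius, and hence meets every translate of every full lattice. ∎

## 5. The period map when the canonical bundle is trivial

In this section we work over $\mathbb C$ and assume that $K_X$ is trivial. The infinitesimal Torelli statement below is a special case of a theorem of Green [Gr]. We include a short proof.

**Proposition 5.1.** *Let $L=nH$ with $n\gg0$. Then $p=N$, and the period map is an immersion.*

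*Proof.* By Serre vanishing and duality, for $n\gg0$ we have
$$H^1(X,\Omega^1_X(-L))=H^2(X,\Omega^1_X(-2L))=H^1(X,T_X(-L))=H^1(X,2L)=0.\tag{6}$$
For $n\gg0$, the multiplication $H^0(X,L)\otimes H^0(X,2L)\to H^0(X,3L)$ is also surjective.

Let $S=\{s=0\}\in|L|$ be smooth. Then $K_S\cong L|_S$. By (6), the restriction $H^0(X,3L)\to H^0(S,3L)$ is surjective. Hence so is
$$H^0(S,L)\otimes H^0(S,2L)\to H^0(S,3L).\tag{7}$$

The Gysin map on $H^{2,0}(S)$ is, up to a nonzero scalar, the coboundary of the residue sequence $0\to K_X\to K_X(L)\to K_S\to0$. Thus $V^{2,0}\cong H^0(X,L)/\mathbb Cs$, and $p=N$.

Let $u\in H^0(X,L)$ represent a tangent vector to $|L|$ at $S$ that is killed by $d\varphi$. Let $\xi\in H^1(S,T_S)$ be its Kodaira–Spencer class. The first summand of (1) is a constant Hodge structure. Griffiths' formula for the derivative of the period map therefore gives
$$\xi\cdot\omega=0\ \text{ in }H^1(S,\Omega^1_S)\qquad\text{for all }\omega\in H^0(S,K_S).$$

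*First, $\xi=0$.* Contraction identifies $T_S$ with $\Omega^1_S(-L)$. The twisted conormal sequence becomes
$$0\to\mathcal O_S(-2L)\to\Omega^1_X(-L)|_S\to T_S\to0.$$
The first two vanishings in (6) give $H^1(S,\Omega^1_X(-L)|_S)=0$. So the coboundary
$$\partial:H^1(S,T_S)\to H^2(S,-2L)=H^0(S,3L)^*$$
is injective.

Multiplication by $\omega\in H^0(S,L)$ maps this sequence to the untwisted conormal sequence, and so commutes with coboundaries. Hence $(\partial\xi)\cdot\omega=0$ in $H^2(S,-L)=H^0(S,2L)^*$. The functional $\partial\xi$ therefore vanishes on the image of (7). It follows that $\xi=0$.

*Second, $u\in\mathbb Cs$.* Since $\xi=0$, the section $u|_S$ of the normal bundle is the image of a section of $T_X|_S$. By (6), that section extends to a vector field $\theta$ on $X$.

Write $s$ in local trivializations as $s_j=g_{jk}s_k$. The functions $\theta(s_j)$ are local lifts of $u|_S$, and
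$$\theta(s_j)-g_{jk}\theta(s_k)=\frac{\theta(g_{jk})}{g_{jk}}\,s_j .$$
Thus the coboundary of $u|_S$ in $H^1(X,\mathcal O_X)$ is, up to a nonzero scalar, the contraction $\iota_\theta c_1(L)$. This coboundary vanishes, because $u|_S$ extends to $X$.

Let $\Theta$ be a nowhere vanishing holomorphic $3$-form on $X$. Then
$$c_1(L)\wedge\iota_\theta\Theta=\pm\,(\iota_\theta c_1(L))\,\Theta=0\quad\text{in }H^1(X,\Omega^3_X).$$
The hard Lefschetz theorem gives $\iota_\theta\Theta=0$. Hence $\theta=0$ and $u|_S=0$. ∎

## 6. Proofs of the main results

### Proof of Theorem A

Fix $H$ and $\Sigma$ as in §3. For $m\gg0$, put $L=2mH$ and choose $S\in|L|$ as in Lemma 3.1. Let $\Delta$ be a real ball centred at $S$.

*The hypotheses of Theorem 4.1 hold.* Hypothesis 2 follows from Proposition 5.1. Adjunction and Riemann–Roch give
$$\chi(S(\mathbb C))=L^3+c_2(X)\cdot L,\qquad p=\tfrac16L^3+\tfrac1{12}c_2(X)\cdot L-1.$$
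Write $b_k(X)$ for the Betti numbers of $X(\mathbb C)$. By the Lefschetz hyperplane theorem, $b_1(S)=b_3(S)=b_1(X)$. Therefore
$$\dim V^{1,1}=\chi(S(\mathbb C))-2+2b_1(X)-b_2(X)-2p=\tfrac23L^3+O(m).$$
Both $p$ and $\dim V^{1,1}$ tend to infinity with $m$. This gives hypothesis 1.

The Lefschetz number of $\sigma$ on $S(\mathbb C)$ equals $\chi(S(\mathbb R))=\chi(\Sigma)$. Using (1), we obtain
$$|\operatorname{tr}(\tau|V)|\le|\chi(\Sigma)|+2+2b_1(X)+b_2(X).$$
The right side is independent of $m$. By (3), $h_+>0$ for $m\gg0$, which is hypothesis 3. Fix such an $m$.

*Construction of the cycle.* Let $\alpha\in\mathrm{Hdg}^4_G(X,\mathbb Z(2))_0$. By Proposition 3.2, $\alpha=i_*\beta$ for some $\beta\in H^2_G(S,\mathbb Z(1))$. Decompose the rational class of $\beta$ according to (1):
$$\beta_{\mathbb Q}=i^*\gamma+v,\qquad \gamma\in H^2(X,\mathbb Q(1)),\quad v\in V_+.$$
Then $\alpha_{\mathbb Q}=c_1(L)\cup\gamma$. Since $\alpha$ has type $(2,2)$, the hard Lefschetz theorem shows that $\gamma$ has type $(1,1)$.

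Let $E$ be the kernel of $i_*:H^2_G(S,\mathbb Z(1))\to H^4_G(X,\mathbb Z(2))$. By (E1), its image in $V_+$ is a subgroup of finite index in $\Lambda_+$. Theorem 4.1 therefore gives $\kappa\in E$ and $b\in\Delta(\mathbb R)$ with
$$v+\kappa_{\mathbb Q}\in F^1_b.$$
This class is real, so it has type $(1,1)$ on $S_b$.

Over the contractible set $\Delta(\mathbb R)$, the family of complex surfaces is $G$-equivariantly trivial as a smooth fibre bundle, by Ehresmann's theorem with a $G$-invariant connection. The inclusions of the fibres in $X(\mathbb C)$ form an equivariant isotopy. So $\beta+\kappa$ transports to a class $\beta_b\in H^2_G(S_b,\mathbb Z(1))$ whose Gysin image is still $\alpha$.

The rational class of $\beta_b$ is $\gamma|_{S_b}+v+\kappa_{\mathbb Q}$, which has type $(1,1)$. By (E3), $\beta_b$ is the class of a real divisor on $S_b$. Viewed as a one-cycle on $X$, this divisor has class $\alpha$. ∎

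### Proof of Corollary B

Simple connectedness implies that $H^1(X,\mathcal O_X)=0$ and that $\mathrm{Pic}(X_{\mathbb C})$ is torsion-free. Its subgroup $\mathrm{Pic}(X)$ is then torsion-free too. Serre duality gives $H^2(X,\mathcal O_X)=0$.

For a variety with $H^2(X,\mathcal O_X)=0$ that satisfies the real integral Hodge conjecture for one-cycles, [BW1, Theorem A] states the following.

* The algebraic classes in $H_1(X(\mathbb R),\mathbb Z/2)$ form the orthogonal complement of the image of $\mathrm{Pic}(X)[2^\infty]$ in $H^1(X(\mathbb R),\mathbb Z/2)$.
* A geometrically irreducible curve of even geometric genus exists if and only if $\mathrm{Pic}(X)[2^\infty]\to\mathrm{Pic}(X_{\mathbb C})^G[2^\infty]$ is surjective.

Here all these torsion groups vanish, so both assertions follow from Theorem A. ∎

### Proof of Theorem C

Take $X=\mathbb P^3_{\mathbb R}$ and $L=\mathcal O(d)$. Then
$$\dim V\ge21,\qquad p=\binom{d-1}{3}\geq 1,\qquad h^{1,1}(S)=\tfrac13(2d^3-6d^2+7d).$$
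By Griffiths' infinitesimal Torelli theorem for hypersurfaces [V2, §6.3], the period map has rank
$$\binom{d+3}{3}-16=p+2d^2-14\geq p.$$
The hyperplane class is fixed by $\tau$. So the Lefschetz fixed point formula and (3) give
$$\chi(S(\mathbb R))=1-\operatorname{tr}(\tau|V)=h^{1,1}(S)-2h_+.$$

If $h_+=0$, the hyperplane class spans the $\tau$-invariant real classes of type $(1,1)$. Hence $\mathrm{Pic}(S)$ has rank one throughout $\mathcal K$.

If $h_+>0$, Theorem 4.1 applies to every real ball $\Delta$ centred in $\mathcal K$. It gives a nonzero rational class in $V_+$ that has type $(1,1)$ on some $S_b$ with $b\in\Delta(\mathbb R)$. By (E1) and (E3), a nonzero multiple is the class of a real divisor. By (1), it is linearly independent of the hyperplane class. Since $\Delta$ was arbitrary, such surfaces are dense in $\mathcal K$. ∎

**Remark.** In Theorem A, the inequality required by Theorem 4.1 holds with equality. If $K_X$ is torsion but nontrivial, then $p=N+1$ and the inequality fails. This is consistent with the complex counterexamples of Benoist and Ottem [BO]. We do not treat threefolds of Kodaira dimension zero whose minimal models are singular.
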